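\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\lv}{\mathsf{l}}
\newcommand{\cc}{\mathsf{c}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Group algebras of higher-rank lattices are just infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every non-zero two-sided ideal in the group algebra of an irreducible lattice in a higher-rank center-free semisimple Lie group has finite codimension. The field is arbitrary, the lattice may be uniform or not, and property (T) is not assumed. An integral form of the result contains both the normal subgroup theorem of Margulis and the integrality of finite-dimensional representations.
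\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected center-free semisimple real Lie group without compact factors and of real rank at least two. In this paper a \emph{higher-rank lattice} is an irreducible lattice $\Gamma$ in such a group. By the normal subgroup theorem of Margulis \cite{Ma}, a homomorphism from $\Gamma$ to any group is either injective or has finite image.

This dichotomy has been extended in several directions. Stuck and Zimmer \cite{SZ} proved it for stabilizers of probability measure preserving actions when $G$ has property (T), and Machado and Yifrach \cite{MY} recently removed that hypothesis for actions of lattices. Bader, Gelander and Levit \cite{BGL} proved it for confined subgroups.

Connes proposed a version for operator algebras, now called character rigidity. It says that a finite factor generated by a unitary representation of $\Gamma$ is either finite-dimensional or the group von Neumann algebra. It was established by Bekka for $\mathrm{SL}_n(\Z)$ \cite{Be}, and then for many more lattices in \cite{PT,Pe,BH,BBHP}. Dogon, Glasner, Gorfine, Hanany and Levit \cite{DGGHL} proved it for all non-uniform lattices.

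The results on characters depend on positivity. However, the dichotomy of Connes has a purely algebraic counterpart, which makes sense for every linear representation over every field. Can the elements of $\Gamma$ satisfy a linear relation in an algebra and still span an infinite-dimensional space?

\begin{definition}
An infinite-dimensional algebra over a field is \emph{just infinite} if each of its non-zero two-sided ideals has finite codimension.
\end{definition}

Our main result answers the question in the negative.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a higher-rank lattice and $\kk$ be any field. Then the group algebra $\kk[\Gamma]$ is just infinite.
\end{theorem}

The normal subgroup theorem is the special case of an ideal containing an element $\gamma-1$. Theorem \ref{thm:main} says that imposing any non-trivial linear relation, such as $\gamma_1+\gamma_2=1$, leaves a finite-dimensional algebra. In particular, every infinite-dimensional simple $\kk[\Gamma]$-module is faithful. We will prove the following stronger statement.

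\begin{theorem}\label{thm:integral}
Let $\Gamma$ be a higher-rank lattice, $\mathcal A$ be a unital algebra over a field, and $\pi:\Gamma\to\mathcal A^\times$ be a homomorphism. Then one of the following holds:
\begin{enumerate}
\item the family $(\pi(\gamma))_{\gamma\in\Gamma}$ is linearly independent, or
\item the subring generated by $\pi(\Gamma)$ is finitely generated as an abelian group.
\end{enumerate}
If $E\subset\Gamma$ is finite and $(\pi(\gamma))_{\gamma\in E}$ is linearly dependent, then the number of generators in (2) is bounded in terms of $\Gamma$ and $E$ only.
\end{theorem}

Take $\mathcal A$ to be a matrix algebra. We see that the eigenvalues of a finite-dimensional representation of $\Gamma$ are algebraic integers in characteristic zero, and that the image is finite in positive characteristic. These facts are usually deduced from the superrigidity theorem over non-Archimedean fields \cite{Ma}. Here they come from the same argument as the normal subgroup theorem.

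Just infinite algebras were studied by Farkas and Small \cite{FS}, and in connection with groups and $C^*$-algebras by Grigorchuk, Musat and R{\o}rdam \cite{GMR}. The closest earlier result known to us concerns unitary representations. Boutonnet and Houdayer \cite{BH} showed that if $G$ is simple then every weakly mixing unitary representation of $\Gamma$ weakly contains the regular one, and so is faithful on $\mathbb C[\Gamma]$. We are not aware of any higher-rank lattice for which Theorem \ref{thm:main} was known, even $\mathrm{SL}_3(\Z)$.

The theorem is not a formal consequence of the normal subgroup theorem or of character rigidity. The group $\mathrm{SL}_3(\mathbb F_2[t])$ has both properties, but $\mathrm M_3(\mathbb F_2[t])$ is a proper infinite-dimensional quotient of its group algebra over $\mathbb F_2$. Likewise, Theorem \ref{thm:integral} fails for $\mathrm{SL}_3(\Z[1/p])$. This is why we work with real Lie groups.

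Our first application is a linear analogue of the Stuck--Zimmer theorem.

\begin{corollary}\label{cor:orbits}
Let $\pi$ be a representation of a higher-rank lattice $\Gamma$ on a vector space $\mathcal V$. Assume that the operators $\pi(\gamma)$ span an infinite-dimensional space. Then for every finite $E\subset\Gamma$ there is $v\in\mathcal V$ such that $(\pi(\gamma)v)_{\gamma\in E}$ is linearly independent. If $\mathcal V$ is a Banach space and each $\pi(\gamma)$ is bounded, then $(\pi(\gamma)v)_{\gamma\in\Gamma}$ is linearly independent for a comeager set of vectors $v$.
\end{corollary}

The second application concerns the problem, going back to Kaplansky, of finding groups for which the augmentation ideal is the only non-trivial ideal of the group algebra; see \cite{BHPS}.

\begin{corollary}\label{cor:rational}
Let $n\ge3$ and let $\kk$ be a field of positive characteristic. The augmentation ideal is the only non-zero proper two-sided ideal of $\kk[\mathrm{PSL}_n(\Q)]$.
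\end{corollary}

\subsection{Main ideas}

We show that modulo the ideal, every long element of $\Gamma$ is a linear combination of shorter ones. This is in the spirit of Dehn's algorithm and of Gr\"obner bases. The shortening is recorded by a $\Gamma$-invariant distance function $\ell$ on $G$, and the goal is to prove that $\ell$ grows sublinearly.

The first step is algebraic. A linear dependence forces the Capelli polynomials to vanish. By varying their free variables we construct relations that shorten a singular geodesic by an arbitrarily large amount, while displacing it sideways by a bounded amount (Proposition \ref{prop:short}).

A typical singular geodesic meets such a relation with positive frequency, so it can be shortened by a definite proportion. The difficulty is that this produces exponentially many terms, and they are no longer typical. We translate them by a random element of the centralizer of the geodesic flow. The centralizer is non-amenable, and its spectral gap makes every term typical again on average. A single translation serves many consecutive pieces of the geodesic, so it costs less than we gain. It follows that $\ell$ is sublinear along typical geodesics (Proposition \ref{prop:typical}). The use of such centralizers goes back to Margulis \cite{Ma}.

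It remains to pass from typical geodesics to all lattice elements. A step of this kind is central to the work of Brown, Fisher and Hurtado \cite{BFH}, where it relies on Ratner's theorems. We use a detour along a large circle in a random flat, together with exponential mixing (Proposition \ref{prop:all}). No analysis of the cusps is needed.

The one deep input is the spectral gap of $L^2(\Gamma\backslash G)$. When $G$ is simple this follows from the representation theory of $G$ alone. In that case the proof is independent of the factor, superrigidity and arithmeticity theorems.

\subsection{Structure of the paper}

In \S\ref{sec:prelim} we fix notation and state the spectral gap theorem. In \S\ref{sec:relations} we introduce relations and the function $\ell$. The shortening relations are constructed in \S\ref{sec:short}. We prove sublinearity along typical geodesics in \S\ref{sec:typical}, and for all lattice elements in \S\ref{sec:all}, where Theorems \ref{thm:main} and \ref{thm:integral} are deduced. The corollaries are proved in \S\ref{sec:further}.

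\section{Semisimple groups and their lattices}\label{sec:prelim}

\subsection{The Standing Assumptions}

Throughout, $G$ and $\Gamma$ are as in the first paragraph of the introduction. The group $\Gamma$ is finitely generated. By irreducibility it meets every proper closed normal subgroup of $G$ trivially. Let $\nu$ be the invariant probability measure on $X=\Gamma\backslash G$. We regard functions on $X$ as left $\Gamma$-invariant functions on $G$.

Fix a maximal compact subgroup $K$. Let $d$ be the left-invariant pseudometric on $G$ pulled back from the symmetric space $G/K$, and write $|g|=d(e,g)$. Every ball contains finitely many elements of $\Gamma$, and $\|\Ad(g)\|$ grows at most exponentially in $|g|$.

\subsection{Bruhat coordinates}

Let $A=\exp\fa$ be a maximal connected split torus orthogonal to $K$, so that $|\exp w|=\|w\|$ for a Euclidean norm on $\fa$. Let $M$ be the centralizer of $A$ in $K$. Choose simple roots, and let $N$ and $\bar N$ be the positive and negative unipotent subgroups. For a simple root $\alpha$, let $H_\alpha\in\fa$ be the unit vector in the direction dual to $\alpha$, and let $S_\alpha$ be the connected rank-one subgroup generated by the root groups of $\pm\alpha$.

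The set $\Omega=\bar NMAN$ is open and conull in $G$. Define
\[
\bb:\Omega\to\fa,\qquad \bb(\bar n\,m\exp(w)\,n)=w .
\]
For each simple root $\alpha$ there is an irreducible real representation $\rho_\alpha$ of $G$ whose highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$, and whose highest weight space is a line $\R e_\alpha$; see \cite{Ti} or \cite{BQ}. Let $e_\alpha^*$ be the functional which equals $1$ on $e_\alpha$ and vanishes on the other weight spaces. Then $\Omega$ is the set where all the functions $e_\alpha^*(\rho_\alpha(g)e_\alpha)$ are non-zero, and
\begin{equation}\label{eq:coefficient}
\chi_\alpha(\bb(g))=\log|e_\alpha^*(\rho_\alpha(g)e_\alpha)| .
\end{equation}
The group $S_\alpha$ fixes $e_{\alpha'}$ for every simple root $\alpha'\ne\alpha$. Hence
\begin{equation}\label{eq:line}
\bb(gy)-\bb(g)\in\R H_\alpha\qquad\text{whenever $y\in S_\alpha$ and $g,gy\in\Omega$.}
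\end{equation}

\subsection{A singular flow}\label{sub:flow}

In \S\ref{sec:short} and \S\ref{sec:typical} we fix a simple root $\beta$ and a unit vector $H\in\fa$ such that $\beta(H)=0$ and $\alpha(H)>0$ for all other simple roots $\alpha$. This is possible because the rank is at least two. Put $a_t=\exp(tH)$ and let $L$ be the centralizer of this flow. The group $L$ is reductive and contains $S_\beta$, so it is not amenable.

Let $U\le\bar N$ and $V\le N$ be the unipotent radicals of the corresponding opposite parabolic subgroups. The maps $u\mapsto a_tua_{-t}$ on $U$ and $v\mapsto a_{-t}va_t$ on $V$ contract exponentially as $t\to\infty$. Multiplication is a diffeomorphism from $U\times L\times V$ onto an open set containing $\Omega$. We write $\lv(ulv)=l$. For $g\in\Omega$ we have $\lv(g)\in\Omega$ and $\bb(\lv(g))=\bb(g)$.

Put $K_L=K\cap L$. Each $l\in L$ lies in $K_L\exp(\cc(l))K_L$ for a unique $\cc(l)\in\fa$ with $\beta(\cc(l))\ge0$. This Cartan projection satisfies $\|\cc(yly')-\cc(l)\|\le|y|+|y'|$. Conjugating the two unipotent parts of $l\in L\cap\Omega$ to the outside, we get
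\begin{equation}\label{eq:cartan}
\cc\bigl(\exp(w/2)\,l\exp(w/2)\bigr)-w\longrightarrow\bb(l)\qquad\text{as }\beta(w)\to\infty ,
\end{equation}
uniformly for $l$ in compact subsets of $L\cap\Omega$.

\subsection{Spectral gap}

The following is known as the strong spectral gap. For simple $G$ it is due to Cowling \cite{Co}. For general irreducible lattices see Kelmer and Sarnak \cite{KS} and the references there, and \cite{KM} for the non-uniform case.

\begin{theorem}\label{thm:gap}
There is $q<\infty$ such that the matrix coefficients of a dense set of vectors in $L^2_0(X)$ belong to $L^q(G)$.
\end{theorem}

We use two standard consequences. The first is exponential mixing \cite{CHH,KM}. There are $\kappa_0>0$ and an $L^2$-Sobolev norm $\mathcal S$ such that
\begin{equation}\label{eq:mixing}
\Bigl|\int_X f(xg)\varphi(x)\,d\nu(x)-\int_X f\,d\nu\int_X\varphi\,d\nu\Bigr|\le e^{-\kappa_0|g|}\,\mathcal S(f)\,\mathcal S(\varphi)
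\end{equation}
for all $g\in G$ and all smooth $f,\varphi$ of finite norm. In particular each $a_t$ with $t\neq0$ is ergodic on $X$.

For the second, let $\mu$ be the normalized Haar measure on $\{y\in L:|y|\le1\}$ and put $\mathcal Pf(x)=\int f(xy)\,d\mu(y)$. Then there is $\kappa>0$ with
\begin{equation}\label{eq:norm}
\|\mathcal Pf\|_2\le e^{-\kappa}\|f\|_2\qquad\forall f\in L^2_0(X).
\end{equation}
Indeed, otherwise $L$ would have almost invariant vectors in $L^2_0(X)$, and hence in each tensor power. Some tensor power embeds in a multiple of the regular representation of $G$. This is impossible, since $L$ is closed and non-amenable.

\section{Relations and a distance function}\label{sec:relations}

Fix distinct elements $\gamma_1,\dots,\gamma_s\in\Gamma$, where $s\ge2$. Let $J$ be the two-sided ideal of $\Z[\Gamma]$ generated by the \emph{Capelli elements}
\begin{equation}\label{eq:capelli}
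\sum_{\sigma\in\mathrm{Sym}(s)}\sgn(\sigma)\;\gamma_{\sigma(1)}\eta_1\gamma_{\sigma(2)}\eta_2\cdots\eta_{s-1}\gamma_{\sigma(s)},\qquad \eta_1,\dots,\eta_{s-1}\in\Gamma .
\end{equation}
This expression is multilinear and alternating in the $\gamma_i$. So it vanishes in any algebra over a field in which the images of the $\gamma_i$ are linearly dependent. Our task is to prove the following.

\begin{theorem}\label{thm:capelli}
The ring $\Z[\Gamma]/J$ is finitely generated as an abelian group.
\end{theorem}

\begin{definition}
A \emph{relation} is a non-empty finite set $\Delta\subset\Gamma$ such that $1$ is congruent modulo $J$ to an integral linear combination of elements of $\Delta$.
\end{definition}

The set $\{e\}$ is a relation. Since $J$ is two-sided, conjugates and products of relations are relations. Relations are also closed under \emph{substitution}: if $\Delta$ is a relation and $\Delta_\delta$ is a relation for each $\delta\in\Delta$, then so is $\bigcup_{\delta\in\Delta}\Delta_\delta\,\delta$. For $g,h\in G$ define
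\[
\ell(g,h)=\inf_{\Delta}\ \max_{\delta\in\Delta}\ d(g,\delta h),
\]
where $\Delta$ runs over all relations. This function need not be symmetric.

\begin{lemma}\label{lem:ell}
Let $g,g',h\in G$ and $\gamma\in\Gamma$.
\begin{enumerate}
\item $0\le\ell(g,h)\le d(g,h)$ and $\ell(\gamma g,\gamma h)=\ell(g,h)$.
\item $\ell(g,h)\le\ell(g,g')+\ell(g',h)$. Hence $\ell$ is $1$-Lipschitz for $d$ in each variable.
\item $\ell(g,h)\le\max_{\delta\in\Delta}\ell(g,\delta h)$ for every relation $\Delta$.
\item If $\ell(e,\gamma)<R$, then $\gamma$ is congruent modulo $J$ to an integral combination of elements $\gamma'\in\Gamma$ with $|\gamma'|<R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the trivial relation and from conjugation. For (2) take a product of relations and note that $d(g,\delta\delta'h)\le d(g,\delta g')+d(g',\delta'h)$. Part (3) follows by substitution. For (4), multiply a congruence $1\equiv\sum c_\delta\delta$ by $\gamma$ on the right.
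\end{proof}

\section{Relations that shorten geodesics}\label{sec:short}

We use the notation of \S\ref{sub:flow}. Suppose that $z^{-1}\delta z=ulv$. Then $zua_t$ is asymptotic to $za_t$ in the past, while $zula_t$ is asymptotic to $\delta za_t$ in the future. So $l$ measures the effect of inserting $\delta$ into the geodesic through $z$. The aim of this section is to find relations all of whose elements shorten this geodesic.

\begin{proposition}\label{prop:short}
There is a constant $C_1>0$ with the following property. Put $Q=\{q\in L:|q|<C_1\}$. For every integer $\tau\ge1$ there are a relation $\Delta$ and an element $z\in G$ such that
\[
z^{-1}\Delta z\subset U\,a_{-\tau}Q\,V .
\]
\end{proposition}

It is essential that $Q$ does not depend on $\tau$.

\subsection{Moving along a simple root}

\begin{lemma}\label{lem:root}
Let $\alpha$ be a simple root, $H'\in\{H_\alpha,-H_\alpha\}$ and $\varepsilon>0$. There are a relation $\Delta$ and $z\in G$ such that $z^{-1}\Delta z\subset\Omega$, and each vector $D\in\bb(z^{-1}\Delta z)$ is non-zero and satisfies $\bigl\|D/\|D\|-H'\bigr\|<\varepsilon$.
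\end{lemma}

\begin{proof}
For $i\ne i'$ consider the function
\[
\theta(x,x')=\frac{e_\alpha^*(\rho_\alpha(x^{-1}\gamma_ix')e_\alpha)}{e_\alpha^*(\rho_\alpha(x^{-1}\gamma_{i'}x')e_\alpha)} .
\]
We claim that its right derivatives in $x'$ along the Lie algebra of $S_\alpha$ do not all vanish identically. Suppose they do. The function is also invariant under right multiplication of $x'$ by the stabilizer of $\R e_\alpha$. The Lie algebras of these two groups generate that of $G$, so $\theta$ is locally constant in $x'$. By irreducibility of $\rho_\alpha$, the functionals $e_\alpha^*\circ\rho_\alpha(x^{-1}\gamma_i)$ and $e_\alpha^*\circ\rho_\alpha(x^{-1}\gamma_{i'})$ are then proportional for every $x$. Thus $\gamma_i\gamma_{i'}^{-1}$ lies in every conjugate of the stabilizer of $\R e_\alpha^*$, and so in a proper closed normal subgroup of $G$. This contradicts the irreducibility of $\Gamma$.

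By the claim and by analyticity, we can choose $x,x'\in G$ such that the functions
\[
\phi_i(y)=\bb(x^{-1}\gamma_ix'y)
\]
are defined near the identity of $S_\alpha$, and each difference $\phi_i-\phi_{i'}$ with $i\ne i'$ is non-constant there. For $y_1,\dots,y_s\in S_\alpha$ near the identity put
\[
b_\sigma=\sum_{j=1}^s\phi_{\sigma(j)}(y_j),\qquad\sigma\in\mathrm{Sym}(s).
\]
By \eqref{eq:line}, all the $b_\sigma$ lie on the line $\sum_i\phi_i(e)+\R H_\alpha$. For $\sigma\ne\sigma'$ the difference $b_\sigma-b_{\sigma'}$ is a non-constant analytic function of $(y_1,\dots,y_s)$. Fix the $y_j$ so that the $b_\sigma$ are pairwise distinct. There is then a permutation $\sigma_0$ such that $b_\sigma-b_{\sigma_0}$ is a positive multiple of $H'$ for every $\sigma\ne\sigma_0$.

Let $w$ tend to infinity along a regular ray in the positive Weyl chamber. By mixing we can choose $\eta_1,\dots,\eta_{s-1}\in\Gamma$, depending on $w$, such that
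\[
(x'y_j)^{-1}\eta_jx=\epsilon_j\exp(w)\epsilon_j'\qquad\text{with }\epsilon_j,\epsilon_j'\to e .
\]
Let $\omega_\sigma\in\Gamma$ be the monomial indexed by $\sigma$ in \eqref{eq:capelli}, and put $g_\sigma=x^{-1}\omega_\sigma x'y_s$. This is the product of the elements $x^{-1}\gamma_{\sigma(j)}x'y_j$ separated by the elements $\epsilon_j\exp(w)\epsilon_j'$. For every simple root $\alpha'$, the operator $e^{-\chi_{\alpha'}(w)}\rho_{\alpha'}(\exp w)$ converges to the projection $e_{\alpha'}^*(\cdot)e_{\alpha'}$. So \eqref{eq:coefficient} shows that $g_\sigma\in\Omega$ for large $w$, and
\[
\bb(g_\sigma)=b_\sigma+(s-1)w+o(1).
\]
The coefficient of $\omega_{\sigma_0}$ in \eqref{eq:capelli} is $\pm1$. Hence $\Delta=\{\omega_\sigma\omega_{\sigma_0}^{-1}:\sigma\ne\sigma_0\}$ is a relation. Write $g_{\sigma_0}=\bar n p$ with $\bar n\in\bar N$ and $p\in MAN$, and put $z=x\bar n$. Then
\[
z^{-1}\omega_\sigma\omega_{\sigma_0}^{-1}z=\bar n^{-1}g_\sigma p^{-1} .
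\]
The value of $\bb$ on this element is $\bb(g_\sigma)-\bb(g_{\sigma_0})=b_\sigma-b_{\sigma_0}+o(1)$. Taking $w$ large enough proves the lemma.
\end{proof}

\subsection{Composing relations}

Call a pair $(x,x')\in G\times G$ \emph{generic} if for every $\gamma\in\Gamma$ we have $x^{-1}\gamma x'=ulv\in ULV$, and the orbit $\{\Gamma xua_t:t\in\R\}$ is dense in $X$. By ergodicity and Fubini's theorem almost every pair is generic. If $(x,x')$ is generic then so is $(x,\gamma x')$ for each $\gamma\in\Gamma$.

\begin{lemma}\label{lem:insert}
Let $\Delta$ be a relation, $z\in G$, and $W\subset L$ be an open set with $z^{-1}\Delta z\subset UWV$. Let $(x,x')$ be generic, and let $\lv(x^{-1}x')=l'l''$ be any factorization in $L$. Then some conjugate $\Delta'$ of $\Delta$ satisfies
\[
\lv(x^{-1}\delta x')\in l'\,W\,l''\qquad\forall\delta\in\Delta' .
\]
\end{lemma}

\begin{proof}
Write $x^{-1}x'=ul'l''v$ and put $z'=xul'$. As $l'$ commutes with the flow, the orbit of $\Gamma z'$ is dense. So $z'a_t=\gamma z''$ for some $t\in\R$, some $\gamma\in\Gamma$, and some $z''$ so close to $z$ that $z''^{-1}\Delta z''\subset UWV$. Put $\Delta'=\gamma\Delta\gamma^{-1}$. The set $UWV$ is invariant under conjugation by $a_t$, so $z'^{-1}\Delta'z'\subset UWV$. Finally $x^{-1}\delta x'=ul'(z'^{-1}\delta z')l''v$.
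\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
The vectors $H_\alpha$ form a basis of $\fa$. So there is $\varepsilon>0$ such that every unit vector has inner product at least $2\varepsilon$ with one of the vectors $\pm H_\alpha$. Apply Lemma \ref{lem:root} with this $\varepsilon$ to each of these finitely many vectors. We get finitely many pairs $(\Delta,z)$ and constants $c,C>0$ with the following property. For each unit vector $\xi\in\fa$, one of the pairs satisfies
\[
\langle\xi,D\rangle\ge2c\quad\text{and}\quad\|D\|\le C-c\qquad\forall D\in\bb(z^{-1}\Delta z).
\]

For a generic pair put $w(x,x')=\cc(\lv(x^{-1}x'))$, and write $\lv(x^{-1}x')=k\exp(w)k'$ with $k,k'\in K_L$ and $w=w(x,x')$. Apply Lemma \ref{lem:insert} with $l'=k\exp(w/2)$, with $l''=\exp(w/2)k'$, and with $W$ a fixed small neighborhood of the finite set $\lv(z^{-1}\Delta z)$. By \eqref{eq:cartan} there is a constant $R_0$ for which the following holds.

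\smallskip
\noindent$(*)$ \emph{Let $(x,x')$ be generic with $\beta(w(x,x'))\ge R_0$, and let $\xi\in\fa$ be a unit vector. There is a relation such that for each of its elements $\delta$, the vector $D=w(x,\delta x')-w(x,x')$ satisfies $\langle\xi,D\rangle\ge c$ and $\|D\|\le C$.}
\smallskip

Put $C_0=(C^2+1)/2c$. Fix $w_0\in\fa$ such that $\beta\ge R_0$ on the ball of radius $C_0+1$ around $w_0$. The same is true around each $w_j=w_0-jH$, since $\beta(H)=0$.

Suppose that $(x,x')$ is generic and $C_0<\|w(x,x')-w_j\|\le C_0+1$. Apply $(*)$ with $\xi$ pointing from $w(x,x')$ to $w_j$. Every element of the resulting relation satisfies
\[
\|w(x,\delta x')-w_j\|^2\le\|w(x,x')-w_j\|^2-2cC_0+C^2=\|w(x,x')-w_j\|^2-1 .
\]
The pairs $(x,\delta x')$ are again generic. So after boundedly many rounds of substitution we obtain a relation all of whose elements satisfy $\|w(x,\delta x')-w_j\|\le C_0$.

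Now start with a generic pair such that $\|w(x,x')-w_0\|\le C_0$. Apply the last paragraph for $j=1,\dots,\tau$ in turn, substituting each time. Let $Q_0=\{l\in L:\|\cc(l)-w_0\|\le C_0\}$, a compact set. We obtain a relation $\Delta$ with $\lv(x^{-1}\delta x')\in a_{-\tau}Q_0$ for all $\delta\in\Delta$. Write $x^{-1}x'=ul_0v$, so that $l_0\in Q_0$, and put $z=xu=x'v^{-1}l_0^{-1}$. Then
\[
z^{-1}\delta z=u^{-1}(x^{-1}\delta x')v^{-1}l_0^{-1}\in U\,a_{-\tau}Q_0Q_0^{-1}\,V .
\]
The compact set $Q_0Q_0^{-1}$ does not depend on $\tau$.
\end{proof}

\section{Sublinear growth along typical geodesics}\label{sec:typical}

For $t\ge0$ put $F_t(x)=\ell(x,xa_t)$. This is a continuous function on $X$ with $0\le F_t\le t$. It satisfies $|F_t-F_{t'}|\le|t-t'|$ and $F_{t+t'}(x)\le F_t(x)+F_{t'}(xa_t)$. By Kingman's subadditive ergodic theorem there is a constant $\lambda\ge0$ such that $F_t/t\to\lambda$ almost everywhere and in $L^1(X)$.

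\begin{proposition}\label{prop:typical}
We have $\lambda=0$.
\end{proposition}

\subsection{Shortening a block}

We first apply one relation many times along a segment. Part (2) of the next lemma bounds how atypical the resulting geodesics can be.

\begin{lemma}\label{lem:block}
For every integer $\tau\ge1$ there are a non-empty open set $O\subset X$, constants $T\ge\tau$ and $C_2\geq 1$, and compact sets $U_*\subset U$ and $V_*\subset V$ with the following properties. For $x\in G$ and $n\ge1$ let
\[
j=j_n(x)=\#\{1\le i\le n:\Gamma xa_{iT}\in O\}.
\]
\begin{enumerate}
\item There is a relation $\Delta_n(x)$ such that each $\delta\in\Delta_n(x)$ satisfies
\[
\delta\,xa_{nT}=x\,u\,a_{nT-\tau j}\,q\,v
\]
for some $u\in U_*$, $v\in V_*$ and $q\in L$ with $|q|\le C_1j$.
\item Write $\zeta(x,\delta)=xua_{nT-\tau j}q$. For every Borel set $B\subset X$ there is a Borel set $B_n\subset X$ with $\nu(B_n)\le C_2^n\nu(B)$, such that $\Gamma\zeta(x,\delta)\notin B$ whenever $\Gamma x\notin B_n$ and $\delta\in\Delta_n(x)$.
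\end{enumerate}
\end{lemma}

\begin{proof}
Take $\Delta$ and $z$ from Proposition \ref{prop:short}. Let $O'$ be a compact neighborhood of $z$ which injects into $X$, and such that $y^{-1}\Delta y\subset Ua_{-\tau}QV$ for all $y\in O'$. For $y\in O'$ and $\delta_0\in\Delta$ write $y^{-1}\delta_0y=u_0l_0v_0$. The elements $u_0$ and $v_0$ lie in compact sets $U_0$ and $V_0$, which we take to contain $e$. Put
\[
\Phi_{\delta_0}(y)=yu_0l_0=\delta_0yv_0^{-1} .
\]
Under the open embedding $G\to G/UL\times G/V$, the map $\Phi_{\delta_0}$ fixes the first coordinate and translates the second by $\delta_0$. So it is a diffeomorphism from a neighborhood of $O'$ onto its image. For a Borel set $B\subset X$ define
\[
B^*=\Bigl(B\cup\{\Gamma y:y\in O',\ \Gamma\Phi_{\delta_0}(y)\in B\text{ for some }\delta_0\in\Delta\}\Bigr)a_{-T}.
\]
By compactness there is a constant $C_2$ such that $\nu(B^*)\le C_2\nu(B)$ for all $B$.

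Choose an open neighborhood $O''$ of $z$ and a compact identity neighborhood $V_1\subset V$ with $O''V_1\subset O'$. Let $O$ be the image of $O''$ in $X$. Fix $T\ge\tau$ so large that $a_{-T}V_1V_0^{-1}a_T\subset V_1$, and that $\Ad(l)$ has norm at most $1/2$ on the Lie algebra of $U$ for all $l\in\{a_T\}\cup a_{T-\tau}Q$.

We construct $\Delta_n(x)$ by induction, starting from $\Delta_0(x)=\{e\}$ and $\zeta=x$. Each $\delta\in\Delta_n(x)$ will come with an element
\begin{equation}\label{eq:zeta}
\zeta=xul=\delta xa_{nT}v,\qquad u\in U,\quad v\in V_1V_0^{-1},
\end{equation}
where $l$ is a product of $j_n(x)$ elements of $a_{T-\tau}Q$ and $n-j_n(x)$ copies of $a_T$.

Suppose this is done at stage $n$. If $\Gamma xa_{(n+1)T}\notin O$, keep $\delta$ and replace $\zeta$ by $\zeta a_T$. Otherwise, since $a_{-T}va_T\in V_1$, we can write $\zeta a_T=\gamma y$ with $\gamma\in\Gamma$ and $y\in O'$. Replace $(\delta,\zeta)$ by all the pairs
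\[
\bigl(\gamma\delta_0\gamma^{-1}\delta,\ \gamma\Phi_{\delta_0}(y)\bigr),\qquad\delta_0\in\Delta .
\]
This is a substitution, so the new set is a relation. Formula \eqref{eq:zeta} holds at stage $n+1$, with $u,l,v$ replaced by
\[
u\cdot(la_T)u_0(la_T)^{-1},\qquad la_Tl_0,\qquad a_{-T}va_T\,v_0^{-1}.
\]
Conjugation by $la_T$ contracts $U$ by a factor $2^{-n-1}$. Hence the elements $u$ stay in a compact set independent of $x$ and $n$. This proves (1).

If a point $\Gamma\zeta$ at stage $n+1$ lies in a set $B$, then its predecessor lies in $B^*$. So (2) holds with $B_n$ obtained by applying the operation $B\mapsto B^*$ exactly $n$ times.
\end{proof}

\subsection{Translating many blocks at once}

\begin{proof}[Proof of Proposition \ref{prop:typical}]
Fix $C_3>0$ such that the ball of radius $\varrho$ in $L$ has Haar measure $O(e^{C_3\varrho})$. Let $\tau\ge1$ be an integer. We will show that
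\begin{equation}\label{eq:goal}
\lambda\tau\le2C_1(2C_3/\kappa+1).
\end{equation}
The right hand side does not depend on $\tau$, so this proves the proposition.

Take the data of Lemma \ref{lem:block} and put $p=\nu(O)>0$. Fix an integer $r$, the number of blocks, with $2C_1C_3pr\ge\log C_2+1$. From now on $\tau$ and $r$ are fixed and $n\to\infty$. Put
\[
\varrho=2C_1prn,\qquad R=\lceil C_3\varrho/\kappa\rceil+1,\qquad t_0=C_4(R+\varrho).
\]
Here $C_4$ is a constant so large that, for large $n$,
\begin{equation}\label{eq:padding}
|y^{-1}a_{t_0}ua_{-t_0}y|\le1\quad\text{and}\quad|y^{-1}a_{-t_0}va_{t_0}y|\le1
\end{equation}
for all $u\in U_*$, $v\in V_*$ and $y\in L$ with $|y|\le R+\varrho$. Finally put
\[
t_1=nT+2t_0,\qquad t_2=t_1-\tau pn .
\]
These are the lengths of a block before and after shortening. Both are comparable to $n$.

\smallskip
\emph{Step 1: the exceptional set.} Let $Y=\{a_{-t}h:0\le t\le t_1,\ h\in L,\ |h|\le\varrho\}$, and define $Y'$ in the same way with $\varrho+1$ in place of $\varrho$. Put $f=F_{t_2}-\int F_{t_2}\,d\nu$ and
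\[
B=\{\zeta\in X:\mathcal P^Rf(\zeta h)>1\text{ for some }h\in Y\}.
\]
For $h\in Y$, the Cauchy--Schwarz inequality gives
\[
|\mathcal P^Rf(\zeta h)|^2\le\int|\mathcal P^{R-1}f(\zeta hy)|^2\,d\mu(y)\ll\int_{Y'}|\mathcal P^{R-1}f(\zeta y)|^2\,dy .
\]
Integrate over $\zeta$ and use \eqref{eq:norm}. This yields
\[
\nu(B)\ll t_1e^{C_3\varrho}\cdot e^{-2\kappa(R-1)}t_1^2\ll n^3e^{-C_3\varrho}.
\]
By the choice of $r$, the set $B_n$ of Lemma \ref{lem:block} satisfies $\nu(B_n)\ll n^3e^{-n}$.

\smallskip
\emph{Step 2: a typical segment.} For $x\in G$ write $x_i=xa_{it_1}$ and $j_i=j_n(x_ia_{t_0})$. If $\Gamma x$ has law $\nu$ then so does each $\Gamma x_ia_{t_0}$. By Step 1 and the ergodic theorems of Kingman and Birkhoff, for each large $n$ we can choose $x$ such that
\begin{equation}\label{eq:choice}
F_{rt_1}(x)=\lambda rt_1+o(n),\qquad j_i=pn+o(n),\qquad\Gamma x_ia_{t_0}\notin B_n
\end{equation}
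for all $0\le i<r$.

The product of the $r$ relations $\Delta_n(x_ia_{t_0})$ is a relation. By Lemma \ref{lem:ell}(3) there are $\delta_i\in\Delta_n(x_ia_{t_0})$ with
\begin{equation}\label{eq:max}
F_{rt_1}(x)\le\ell(x_0,\delta_0\delta_1\cdots\delta_{r-1}x_r).
\end{equation}
Let $u_i,q_i,v_i$ and $\zeta_i$ be the elements attached to $\delta_i$ by Lemma \ref{lem:block}. Note that $\Gamma\zeta_i\notin B$. Put $z_i=x_i\,a_{t_0}u_ia_{-t_0}$. Then
\begin{equation}\label{eq:blocks}
\delta_ix_{i+1}=z_i\,a_{t_1-\tau j_i}\,q_i\,(a_{-t_0}v_ia_{t_0}),\qquad\zeta_i=z_i\,a_{t_1-t_0-\tau j_i}\,q_i .
\end{equation}

\smallskip
\emph{Step 3: the translation.} Put $h_0=e$ and $h_i=(q_0\cdots q_{i-1})^{-1}$ for $1\le i\le r$. For large $n$ we have $j_i\le2pn$, and so $|h_i|\le\varrho$. Let $y\in L$ with $|y|\le R$. By \eqref{eq:max}, the triangle inequality and $\Gamma$-invariance,
\[
F_{rt_1}(x)\le2R+\varrho+\sum_{i=0}^{r-1}\ell(x_ih_iy,\ \delta_ix_{i+1}h_{i+1}y).
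\]
By \eqref{eq:padding}, the element $x_ih_iy$ is within distance $1$ of $z_ih_iy$. Since $q_ih_{i+1}=h_i$, formulas \eqref{eq:blocks} and \eqref{eq:padding} show that $\delta_ix_{i+1}h_{i+1}y$ is within distance $1$ of $z_ih_iy\,a_{t_1-\tau j_i}$. Moreover $t_1-\tau j_i=t_2+o(n)$. Therefore
\[
F_{rt_1}(x)\le2R+\varrho+\sum_{i=0}^{r-1}F_{t_2}(z_ih_iy)+o(n),
\]
uniformly in $y$.

Average this inequality over $y$ with respect to $\mu^{*R}$. The $i$-th summand becomes $\mathcal P^RF_{t_2}(z_ih_i)$. By \eqref{eq:blocks},
\[
z_ih_i=\zeta_i\,a_{-(t_1-t_0-\tau j_i)}\,h_{i+1}\in\zeta_iY .
\]
As $\Gamma\zeta_i\notin B$, this summand is at most $\int F_{t_2}\,d\nu+1=\lambda t_2+o(n)$. Together with \eqref{eq:choice} we get
\[
\lambda\tau prn=\lambda r(t_1-t_2)\le2R+\varrho+o(n)=(2C_3/\kappa+1)\,2C_1prn+o(n).
\]
Dividing by $prn$ gives \eqref{eq:goal}.
\end{proof}

\section{Proof of the main theorems}\label{sec:all}

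For $w\in\fa$ put $\Psi(w)=\int_X\ell(x,x\exp w)\,d\nu(x)$.

\begin{lemma}\label{lem:average}
We have $\Psi(w)=o(\|w\|)$ as $w\to\infty$.
\end{lemma}

\begin{proof}
The function $\Psi$ is subadditive and satisfies $0\le\Psi(w)\le\|w\|$. It is invariant under the Weyl group, since $\ell$ is right $K$-invariant in each variable. Hence $\psi(w)=\lim_{t\to\infty}\Psi(tw)/t$ exists, uniformly on the unit sphere. The function $\psi$ is continuous, non-negative, positively homogeneous, subadditive and Weyl invariant. By Proposition \ref{prop:typical} it vanishes on every wall of the positive chamber. As the rank is at least two, each vector in the chamber is a sum of vectors lying on its walls. So $\psi=0$.
\end{proof}

\begin{proposition}\label{prop:all}
We have $\ell(e,\gamma)=o(|\gamma|)$ as $\gamma\to\infty$ in $\Gamma$.
\end{proposition}

\begin{proof}
Write $\gamma=k\exp(w)k'$ with $k,k'\in K$ and $w$ in the closed positive chamber. Put $R=\|w\|=|\gamma|$. All constants below are independent of $\gamma$.

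Let $p\in P=MAN$ and $\bar n\in\bar N$ be independent random elements, with fixed smooth densities supported in small identity neighborhoods. Consider the random element
\[
x=k\,p\,\exp(w)\bar n\exp(-w).
\]
The elements $\exp(w)\bar n\exp(-w)$ and $p'=\exp(-w)p\exp(w)$ stay near the identity, because $w$ is dominant. We have $x\exp(w)=\gamma k'^{-1}p'\bar n$. So $x$ is at bounded distance from $e$, and $x\exp(w)$ is at bounded distance from $\gamma$. It therefore suffices to bound the expectation of $\ell(x,x\exp w)$.

The law of $\Gamma x$ has a smooth density $\varphi$. It is obtained from fixed bump functions by a rescaling by $\Ad(\exp w)$, and it is supported in a fixed compact set. Hence $\mathcal S(\varphi)\le e^{C_5R}$ for some constant $C_5$ and all large $R$. Put $T=(C_5/\kappa_0+1)R$ and fix a dominant unit vector $H_0\in\fa$. We go from $0$ to $w$ in $\fa$ in three legs:
\[
0\ \longrightarrow\ -TH_0\ \longrightarrow\ w+TH_0\ \longrightarrow\ w .
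\]

\smallskip
\emph{The first leg.} For all $t\ge0$, the element $x\exp(-tH_0)$ is at bounded distance from $kp\bar n\exp(-tH_0)$. The point $\Gamma kp\bar n$ has bounded density with respect to $\nu$. By Lemma \ref{lem:average},
\[
\mathbb E\,\ell\bigl(x,x\exp(-TH_0)\bigr)\ll\Psi(-TH_0)+1=o(R).
\]

\smallskip
\emph{The third leg.} Write $p'\bar n=\bar n'p''$ with $\bar n'\in\bar N$ and $p''\in P$. Both factors are bounded. For fixed $p$, the map $\bar n\mapsto\bar n'$ is a diffeomorphism close to the identity, so $\bar n'$ has bounded density. Let $\hat p$ be an independent copy of $p$ and put $\hat x=\gamma k'^{-1}\bar n'\hat p$. Then $\Gamma\hat x$ has bounded density with respect to $\nu$. For all $t\ge0$, the element $x\exp(w+tH_0)$ is at bounded distance from $\hat x\exp(tH_0)$. Hence
\[
\mathbb E\,\ell\bigl(x\exp(w+TH_0),x\exp w\bigr)\ll\Psi(-TH_0)+1=o(R).
\]

\smallskip
\emph{The second leg.} Since $\dim\fa\ge2$, we can go from $-TH_0$ to $TH_0$ along a half circle of radius $T$, and then straight to $w+TH_0$. This path has length $\pi T+R$, and all its points have norm at least $T$. Fix a large number $t_0$. Choose points $w_0,\dots,w_m$ along the path, starting and ending at its endpoints, with $\|w_{i+1}-w_i\|\le t_0$ and $m\le(\pi T+R)/t_0+1$.

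The functions $f_i(y)=\ell(y,y\exp(w_{i+1}-w_i))$ on $X$ are bounded by $t_0$ and are uniformly continuous, with a modulus depending only on $t_0$. Convolving on the right with a smooth bump function, we approximate each $f_i$ uniformly within $1$ by a smooth function whose Sobolev norm is bounded in terms of $t_0$. Now \eqref{eq:mixing} gives
\[
\mathbb E\,\ell(x\exp w_i,x\exp w_{i+1})=\int_Xf_i(y\exp w_i)\varphi(y)\,d\nu(y)\le\Psi(w_{i+1}-w_i)+2+O_{t_0}(e^{-\kappa_0R}).
\]

Summing over $i$ and adding the other two legs, we obtain
\[
\limsup_{\gamma\to\infty}\frac{\ell(e,\gamma)}{|\gamma|}\ll\frac1{t_0}\Bigl(2+\sup_{\|w'\|\le t_0}\Psi(w')\Bigr),
\]
with an implied constant independent of $t_0$. By Lemma \ref{lem:average} the right hand side tends to zero as $t_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:capelli}]
By Proposition \ref{prop:all} there is $R_1>0$ such that $\ell(e,\gamma)<|\gamma|/2$ whenever $|\gamma|>R_1$. By Lemma \ref{lem:ell}(4), each such $\gamma$ is congruent modulo $J$ to an integral combination of elements of less than half its length. It follows by induction that the finite set $\{\gamma\in\Gamma:|\gamma|\le R_1\}$ generates the additive group of $\Z[\Gamma]/J$.
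\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Suppose that $(\pi(\gamma))_{\gamma\in E}$ is linearly dependent, where $E=\{\gamma_1,\dots,\gamma_s\}$. We may assume that $s\ge2$. The ring homomorphism $\Z[\Gamma]\to\mathcal A$ defined by $\pi$ kills the elements \eqref{eq:capelli}. So its image is a quotient of $\Z[\Gamma]/J$. The ideal $J$ depends only on $E$, and Theorem \ref{thm:capelli} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $I$ be a non-zero ideal of $\kk[\Gamma]$. The images of the elements of $\Gamma$ in $\kk[\Gamma]/I$ are linearly dependent. By Theorem \ref{thm:integral} they generate a finitely generated abelian group. As they span $\kk[\Gamma]/I$, this algebra is finite-dimensional.
\end{proof}

\section{Further results and implications}\label{sec:further}

\subsection{Linearly independent orbits}

We use a lemma of Amitsur \cite{Am}. It says that if $T_1,\dots,T_s$ are linear operators such that $T_1v,\dots,T_sv$ are linearly dependent for every vector $v$, then some non-trivial linear combination of the $T_i$ has finite rank.

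\begin{proof}[Proof of Corollary \ref{cor:orbits}]
Suppose that $(\pi(\gamma)v)_{\gamma\in E}$ is dependent for every $v$. By Amitsur's lemma, the ideal $I\subset\kk[\Gamma]$ of elements acting with finite rank is non-zero. By Theorem \ref{thm:main} it has finite codimension.

An ideal of finite codimension in a finitely generated algebra is finitely generated both as a right ideal and as a left ideal. If $f_1,\dots,f_m$ generate $I$ as a right ideal, then $I\mathcal V=\sum_if_i\mathcal V$ is finite-dimensional. So its annihilator $I'$ has finite codimension. The quotient $I/I'I$ is a finitely generated left module over $\kk[\Gamma]/I'$, so $I'I$ has finite codimension as well. Since $I'I$ annihilates $\mathcal V$, this contradicts the assumption on $\pi$.

Now let $\mathcal V$ be a Banach space. For each finite $E$, the set of vectors $v$ for which $(\pi(\gamma)v)_{\gamma\in E}$ is independent is open and non-empty. It is also dense. Indeed, on a line through one of its points, its complement lies in the zero set of a non-zero polynomial. Baire's theorem completes the proof.
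\end{proof}

\subsection{Groups of rational points}

The reduction below is a variant of the commutator argument behind the classical intersection theorems for group rings \cite{Pa}.

\begin{proof}[Proof of Corollary \ref{cor:rational}]
Put $\Lambda=\mathrm{PSL}_n(\Q)$ and $\Gamma=\mathrm{PSL}_n(\Z)$. The congruence subgroups of $\Gamma$ form a basis of identity neighborhoods for a Hausdorff group topology on $\Lambda$. Let $I$ be a non-zero proper ideal of $\kk[\Lambda]$. We first show that $I\cap\kk[\Gamma]\ne0$.

Consider the finite sets $E\subset\Lambda$ such that for every congruence subgroup $W$, some non-zero element of $I$ is supported in $EW$. The support of any non-zero element of $I$ is such a set. Take one of minimal size, and translate it so that $e\in E$. Suppose that $|E|\ge2$.

Let $W$ be a small congruence subgroup, and let $f\in I$ be non-zero and supported in $EW$. Write $f=\sum_{g\in E}f_g$, with the $f_g$ supported in the disjoint cosets $gW$. By minimality, every $f_g$ is non-zero once $W$ is small enough. As $W$ is Zariski dense and the center is trivial, there is $\eta\in W$ such that the map $(g,h)\mapsto g\eta h$ is injective on pairs from the support of $f$. Then
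\[
f_e\eta f-f\eta f_e=\sum_{g\in E\setminus\{e\}}(f_e\eta f_g-f_g\eta f_e)
\]
is a non-zero element of $I$ supported in $W(E\setminus\{e\})W$. For any given congruence subgroup $W'$, this set lies in $(E\setminus\{e\})W'$ when $W$ is small. This contradicts minimality. Hence $E=\{e\}$, and so $I\cap\kk[\Gamma]\neq0$.

By Theorem \ref{thm:integral}, the image of $\Gamma$ in $\kk[\Lambda]/I$ generates a finitely generated abelian group. This group is finite, since the characteristic is positive. So the homomorphism $\Lambda\to(\kk[\Lambda]/I)^\times$ is not injective. As $\Lambda$ is simple, the homomorphism is trivial. Thus $I$ contains the augmentation ideal, and therefore equals it.
\end{proof}

\end{document}
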